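\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\spn}{span}

\title[Bounds in the polynomial Szemer\'edi theorem in low characteristic]{Bounds in the polynomial Szemer\'edi theorem over finite fields of low characteristic}
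\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergelson, Leibman and McCutcheon proved that a subset of $\F_q$ with no progression $x, x+P_1(y),\dots,x+P_m(y)$, where $P_i(0)=0$, has density $o(1)$. We give bounds in this theorem for \emph{every} family of polynomials when $q=p^k$ and $p$ is fixed. The polynomials may be linearly dependent or inseparable, and their degrees may exceed $p$.

For polynomials over $\F_p$ and almost all $k$, the density is $O(\exp(-c(\log\log k)^{1/3}))$. For all $k$ we prove a weaker, tower-type bound. This bound is uniform in the coefficients, and it remains nontrivial for degrees as large as $q^{o(1)}$ as long as the derivational degrees are bounded. For separable polynomials over $\F_p$ of any degree, the density is $O((\log\log q)^{-c})$ for all $k$, and the same bound holds in $\F_p[t]$.
\end{abstract}

\maketitle

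\section{Introduction}

This paper makes the polynomial Szemer\'edi theorem quantitative over finite fields of fixed characteristic. Ackelsberg and Bergelson \cite{ab1} found the sharp exponent for two-point configurations in this setting. They showed that the difficulties caused by degrees above the characteristic come from additive polynomials. We treat configurations with any number of points. Our main results are the following:
\begin{itemize}
\item an explicit bound for every polynomial progression over every field $\F_{p^k}$, which allows the degrees to grow with the field;
\item a ``reasonable'' bound, meaning one with a bounded number of logarithms, for every progression defined over $\F_p$ and almost every $k$;
\item a bound of the shape $(\log\log q)^{-c}$ for every separable progression defined over $\F_p$ and every $k$.
\end{itemize}

\subsection{Notation}
The prime $p$ is fixed and $q=p^k$. Subspaces, dimensions, linear maps and multilinear forms are taken over $\F_p$. We write $\E$ for an average over a finite set and $\langle f,g\rangle=\E fg$. A function is \emph{bounded} if it takes values in $[-1,1]$. The quantity $\log^*x$ is the number of times the logarithm must be applied to $x$ to reach a number at most $1$.

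The \emph{derivational degree} $\wt P$ of a polynomial $P(y)$ is the largest base $p$ digit sum of an exponent occurring in $P$. Constants have derivational degree $0$. For example, $\wt(y^{1+p^a})=2$ for all $a\ge1$, and $\wt P\le 1$ exactly when $P-P(0)$ is additive.

A \emph{family} is a list $\cP=(P_0,\dots,P_m)$ of distinct polynomials with $m\ge1$, $P_0=0$ and $P_i(0)=0$. A progression $(x+P_i(y))_{i=0}^m$ is \emph{nontrivial} if its terms are distinct. We write $\ex(\cP,\F_q)$ for the largest density of a subset of $\F_q$ with no nontrivial progression.

\subsection{The polynomial Szemer\'edi theorem over finite fields}
The theorem of Bergelson and Leibman \cite{bl} has the following finite field version.

\begin{theorem}[{\cite[Theorem 5.16]{blm}}]\label{thm:blm}
Let $P_1,\dots,P_m\in\mathbb{Z}[y]$ vanish at $0$. If $A\subseteq\F_q$ contains no configuration $\{x,x+P_1(y),\dots,x+P_m(y)\}$ with $y\ne0$, then $|A|=o(q)$.
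\end{theorem}

The proof is ergodic and gives no rate. For $m=1$ and fixed $p$, Green \cite{green} and Li and Sauermann \cite{ls} obtained power savings, and Ackelsberg and Bergelson \cite{ab1} proved $|A|\ll q^{1/2}$. For longer progressions, Peluse \cite{peluse} proved a power saving for linearly independent polynomials in large characteristic. This was carried over to fixed characteristic in \cite{ab2}, under an equidistribution hypothesis that replaces independence.

Much less is known for dependent families. Over $\mathbb{Z}$ and large prime fields, special classes were treated in \cite{prendiville,leng,as,bgs}, among other works. Peluse \cite[Problem 3.14]{survey} asked for reasonable bounds for general families in function fields. To our knowledge, no bound for general families has been published in fixed characteristic. Our first result provides one.

\begin{theorem}\label{thm:all}
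Let $\cP$ be a family of $m+1$ polynomials in $\F_q[y]$, of derivational degree at most $w$ and degree at most $D$, where $D\ge2$. Then
\[
\ex(\cP,\F_q)\le C\exp\left(-c\log^*\frac{\log q}{\log D}\right),
\]
where $C,c>0$ depend only on $p$, $m$ and $w$.
\end{theorem}

\begin{remark}
The bound tends to $0$ whenever $D=q^{o(1)}$. It applies, for instance, to $x,\ x+y,\ x+y^{p^a},\ x+y^{1+p^a}$ for any $1\le a=o(k)$. In this range even the qualitative conclusion appears to be new. At degree $q^{1/2}$ the problem becomes multidimensional. Indeed, if $k$ is even, $P_1=y+y^{\sqrt q}$ and $P_2=\theta P_1$ with $\theta\notin\F_{\sqrt q}$, then the progressions are the corners in $\F_{\sqrt q}^2$.
\end{remark}

\subsection{Reasonable bounds for almost all fields}
The bound improves greatly when $\F_q$ has subfields of many different sizes, as it does for a typical $k$.

\begin{theorem}\label{thm:most}
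There is a set $\cK\subseteq\mathbb{N}$ of natural density $1$, containing all sufficiently large powers of each integer $a\ge2$, with the following property. For every family $\cP$ in $\F_p[y]$ there is $c=c(p,\cP)>0$ such that
\[
\ex(\cP,\F_{p^k})\ll_{p,\cP}\exp\left(-c(\log\log k)^{1/3}\right)\qquad\text{for all }k\in\cK.
\]
\end{theorem}

\subsection{Separable polynomials and function fields}
As in \cite{ab1}, a polynomial is \emph{separable} if none of its nonconstant monomials has exponent divisible by $p$. For separable families no subfields are needed. The next theorem also answers Peluse's problem for these families.

\begin{theorem}\label{thm:sep}
Let $\cP$ be a family of separable polynomials in $\F_p[y]$. There is $c=c(p,\cP)>0$ such that
\[
\ex(\cP,\F_{p^k})\ll_{p,\cP}(\log k)^{-c}\qquad\text{for all }k\ge2.
\]
The same bound holds for the density of any subset of $\{x\in\F_p[t]:\deg x<k\}$ with no nontrivial progression.
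\end{theorem}

These results leave one case unsettled. For a general inseparable family and an exponent $k$ with few divisors, such as a prime, we obtain only the bound of Theorem \ref{thm:all}.

\subsection{Method}
We use a density increment argument on cosets of subspaces. The familiar obstacle is that an increment occurs on an arbitrary small subspace, which need not contain any progression. We avoid this by planning all the increments in advance.

Let $y$ range over a subspace $Y$, and apply the Cauchy--Schwarz inequality with shifts $h$ from a much smaller subspace. This controls the count of progressions by box norms along subspaces $L_h(Y)$, where $L_h$ is an additive polynomial. For a term $y^2$, for example, $L_h(y)=2hy$. If $Y$ contains preimages of a subspace $W$ under all the maps $L_h$, then the count is controlled by a Gowers norm along $W$. We choose $W$ to contain a large polynomial family of smaller subspaces of the same kind. The Chevalley--Warning theorem then places the increment on one of them.

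The argument needs only correlation with multilinear forms. This matters because such a correlation is known with good bounds in every characteristic \cite{gm,mil}.

\subsection{Outline of the paper}
Section \ref{sec:pet} contains the box norm estimate, and Section \ref{sec:inc} the density increment. The nested subspaces are built in Section \ref{sec:nest}. Theorems \ref{thm:all}, \ref{thm:most} and \ref{thm:sep} are proved in Sections \ref{sec:all}, \ref{sec:most} and \ref{sec:sep}. Implied constants may depend on $p,m,w$, and in the last two sections also on $\cP$.

\section{Box norm estimates in characteristic $p$}\label{sec:pet}

In this section and the next, the ambient ring is $\F_q$ or $\F_p[t]$, and all subspaces are finite. Let $X$ be a coset of a subspace $V$, and let $G_1,\dots,G_s\le V$. For $f:X\to\mathbb{R}$, put $\Delta_gf(x)=f(x)f(x+g)$ and
\[
\|f\|_{G_1,\dots,G_s}^{2^s}=\E_{x\in X}\ \E_{g_i\in G_i}\Delta_{g_1}\cdots\Delta_{g_s}f(x).
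\]
When every $G_i$ equals $W$, we write $\|f\|_{U^s(W)}$. These seminorms are at least $|\E f|$. They do not decrease when a subspace is shrunk or a further subspace is appended (see \cite[Section 2.1]{kuca}). If $\lambda_i:Y\to V$ are linear and $f,f_i$ are bounded, then $s$ applications of the Cauchy--Schwarz inequality give the usual estimate
\begin{equation}\label{eq:vn}
\Big|\E_{x\in X,\,y\in Y}f(x)\prod_{i=1}^sf_i(x+\lambda_i(y))\Big|\le\|f\|_{\lambda_1(Y),\dots,\lambda_s(Y)}.
\end{equation}
If $Y$ is a subspace with $P_i(Y)\subseteq V$ for all $i$, we set
\[
\Lambda_{X,Y}(f_0,\dots,f_m)=\E_{x\in X,\,y\in Y}\prod_{i=0}^mf_i(x+P_i(y)).
\]

For a polynomial in $y$ and other variables, $\wt$ refers to $y$ alone. For a new variable $h$, write $\partial_hQ=Q(y+h)-Q(y)$. By Lucas's theorem, $y^ah^{n-a}$ occurs in $(y+h)^n$ exactly when each digit of $a$ is at most the corresponding digit of $n$. Different pairs $(n,a)$ give different monomials. Hence
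\begin{equation}\label{eq:wt}
\wt Q\ge1\quad\Longrightarrow\quad\partial_hQ\ne0\ \text{ and }\ \wt\partial_hQ=\wt Q-1.
\end{equation}

The next lemma is a form of Bergelson's PET induction \cite{pet}. Running the induction on the derivational degree is an idea from \cite{ab2}. We give the proof because we need the shifts to lie in a small subspace.

\begin{lemma}\label{lem:pet}
Let $\cP$ have derivational degree at most $w$ and degree at most $D$. There are integers $r\ge w$ and $s\ge1$, depending only on $m$ and $w$, and nonzero polynomials $L_{j,a}(h_1,\dots,h_r,y)$ for $0\le j\le m$ and $1\le a\le s$, with the following properties.
\begin{enumerate}[(i)]
\item Each $L_{j,a}$ is additive in $y$ and has total degree at most $D$. Its coefficients lie in the span of the coefficients of $\cP$.
\item Let $H\le Y$ and $V$ be subspaces with $P_i(Y)\subseteq V$ for all $i$. For bounded functions $f_i$ on a coset $X$ of $V$, and for every $j$,
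\[
|\Lambda_{X,Y}(f_0,\dots,f_m)|^{2^r}\le\E_{h\in H^r}\|f_j\|_{L_{j,1}(h,Y),\dots,L_{j,s}(h,Y)}.
\]
\item If all the $P_i$ are separable, then each $L_{j,a}$ contains a monomial $\mu(h)y$ such that no monomial $(\mu(h)y)^{p^n}$ with $n\ge1$ occurs in $L_{j,a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $j$. We work with lists of polynomials in $y$ and some variables $h_1,h_2,\dots$. One of the functions $f_i$ is attached to each member, and $f_j$ is attached to a distinguished member $Q_*$. The \emph{average} of a list is $\E_{x,y}\prod_Qf_Q(x+Q)$, which is a function of the $h$'s. We maintain three conditions:
\begin{itemize}
\item $0$ is a member;
\item $\wt Q_*$ is maximal among the members;
\item the \emph{difference} $Q_*-Q$ has $\wt\ge1$ for every other member $Q$.
\end{itemize}
To start, subtract from all of $\cP$ a member $P_i$ maximizing $\wt(P_j-P_i)$. This amounts to translating $x$.

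Suppose $\wt Q_*\ge2$, and let $\Phi(x,y)$ be the product of the factors with $\wt Q\ge1$. The other factors do not depend on $y$. So the square of the average is at most
\[
\E_{x,y}\Big|\E_{h\in H}\Phi(x,y+h)\Big|^2=\E_{h\in H}\E_{x,y}\Phi(x,y)\Phi(x,y+h).
\]
The \emph{leading part} of $Q$ is the sum of its terms of largest derivational degree. Choose a member $R$ of least positive derivational degree, with leading part different from that of $Q_*$ if possible. The new list consists of $Q(y)-R(y)$ and $Q(y+h)-R(y)$ for all members $Q$ with $\wt Q\ge1$. Its distinguished member is $Q_*(y+h)-R(y)$. All values of these polynomials lie in $V$, being integer combinations of values of the $P_i$ on $Y$.

The new list contains $0$. Its differences have the forms
\begin{equation}\label{eq:diff}
(Q_*-Q)(y+h)\qquad\text{and}\qquad\partial_hQ_*+(Q_*-Q)(y),
\end{equation}
where $Q=Q_*$ is allowed in the second form. Every term of $\partial_hQ_*$ involves $h$, so by \eqref{eq:wt} both forms have $\wt\ge1$. If the leading parts of $R$ and $Q_*$ differ, the new distinguished member has derivational degree $\wt Q_*$, which is still maximal. Otherwise all members with $\wt\ge1$ share one leading part. Then all new members have derivational degree at most $\wt Q_*-1$, and the distinguished one attains this value by \eqref{eq:wt}. So the three conditions persist.

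Let $n_v$ be the number of distinct leading parts of derivational degree $v$. The step lowers $n_{\wt R}$ by one and preserves $n_v$ for $v>\wt R$. Thus $(n_w,\dots,n_1)$ decreases lexicographically, while the length of the list at most doubles. By K\"onig's lemma, the number of steps is bounded in terms of $m$ and $w$.

The process stops when $\wt Q_*=1$. Take the $L_{j,a}$ to be the final differences with the terms free of $y$ removed. Then (i) is clear, and (ii) follows from \eqref{eq:vn}. We make $r$ and $s$ uniform by adding unused variables and repeating polynomials.

For (iii), we claim that every difference $Q'$ has the following property. There are $i\ne j$ and a set $J$ of $h$-variables such that the terms of $Q'$ involving exactly the $h$-variables in $J$ add up to the iterated difference $\partial_J(P_j-P_i)$, and this polynomial has derivational degree $\wt Q'$.

Initially $J=\emptyset$. For the first form in \eqref{eq:diff}, keep the data of $Q_*-Q$. For the second form, keep the data of $Q_*-Q$ if $\wt(Q_*-Q)\ge\wt Q_*-1$. Otherwise take the data of the difference $Q_*-0$ and add $h$ to $J$. This proves the claim.

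At the end $|J|=\wt(P_j-P_i)-1$. Let $y^n$ occur in the leading part of $P_j-P_i$. As $p\nmid n$, Lucas's theorem shows that $\partial_Jy^n$ contains a monomial $\mu(h)y$. Every term of $\partial_J(P_j-P_i)$ has total degree prime to $p$, so (iii) follows.
\end{proof}

\section{The density increment}\label{sec:inc}

A map on a subset of a product of vector spaces is a \emph{Freiman multihomomorphism} if it respects additive quadruples in each variable when the other variables are fixed. The following theorem holds for every prime $p$.

\begin{theorem}[Mili\'cevi\'c {\cite[Theorem 4]{mil}}]\label{thm:mil}
Let $G_1,\dots,G_n,G$ be finite-dimensional vector spaces over $\F_p$. Let $B\subseteq G_1\times\dots\times G_n$ have density $\beta$, and let $\phi:B\to G$ be a Freiman multihomomorphism. Then $\phi$ agrees with a multiaffine map on a set of density at least $\exp(-C\log^C(2/\beta))$, where $C=C(n,p)$.
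\end{theorem}

Gowers and Mili\'cevi\'c \cite{gm} first proved this with an iterated exponential bound. Their version is enough for Theorem \ref{thm:all}. It also gives Theorems \ref{thm:most} and \ref{thm:sep} with a bounded number of additional logarithms. The deduction below is standard (compare \cite{gm}). We write $e_p(x)=e^{2\pi ix/p}$.

\begin{corollary}\label{cor:inv}
Let $a\ge1$, and let $f$ be a bounded function on $W$ with $\|f\|_{U^{a+1}(W)}\ge\eta$. Then there is a multiaffine map $\alpha:W^a\to\F_p$ with
\[
\E_{x\in W,\,h\in W^a}\Delta_{h_1}\cdots\Delta_{h_a}f(x)\,e_p(\alpha(h))\ge c_a(\eta):=\exp(-C\log^C(2/\eta)),
\]
where $C=C(a,p)$.
\end{corollary}

\begin{proof}
We may assume $\eta\le1/2$. For $h$ in a set $B\subseteq W^{a-1}$ of density $\eta^{O(1)}$, the function $f_h=\Delta_{h_1}\cdots\Delta_{h_{a-1}}f$ has a Fourier coefficient $|\widehat{f_h}(\phi(h))|\ge\eta^{O(1)}$.

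Fix all variables but one, in such a way that the resulting slice of $B$ has at least half the density of $B$. By the argument of \cite[Proposition 6.1]{gowers}, $\phi$ respects $\eta^{O(1)}|W|^3$ additive quadruples of this slice. By the Balog--Szemer\'edi--Gowers theorem and \cite{ggmt}, $\phi$ agrees with an affine map on $\eta^{O(1)}|W|$ points of the slice. Keep only these points in each such slice, and repeat for each variable in turn. What remains is a Freiman multihomomorphism on a set of density $\eta^{O(1)}$.

Theorem \ref{thm:mil} gives a multiaffine map $\Phi$ with $\E_h|\widehat{f_h}(\Phi(h))|^2\ge c_a(\eta)$. (For $a=1$ this is immediate.) Expanding the square gives the result with $\alpha=-\Phi(h_1,\dots,h_{a-1})\cdot h_a$.
\end{proof}

\begin{definition}
Fix an integer $K$ and a class $\cC$ of subspaces. A subspace is \emph{$0$-rich} for $\cC$ if it belongs to $\cC$. For $a\ge1$, a subspace $W$ is \emph{$a$-rich} for $\cC$ if any $K$ multilinear forms $W^a\to\F_p$ vanish identically on a common subspace $W'\le W$ that is $(a-1)$-rich for $\cC$.
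\end{definition}

\begin{lemma}\label{lem:flat}
For each $a\ge0$ there is $C=C(a,p)$ with the following property. Let $M\ge2$, $0<\eta\le1/2$ and $K\ge\exp(C\log^C(M/\eta))$. Let $W$ be $a$-rich for $\cC$, and let $\varphi$ be a real function on a coset of $W$ such that
\[
|\langle u,\varphi\rangle|\le M\|u\|_{U^{a+1}(W)}\qquad\text{for all real functions }u.
\]
Then this coset can be partitioned into cosets of members of $\cC$ so that $\varphi$ is within $\eta$ in $L^1$ of a function that is constant on each cell.
\end{lemma}

\begin{proof}
If $a=0$, then $\varphi$ is constant. Let $a\ge1$. Let $\Psi$ be the set of functions
\[
\psi(x)=\pm\operatorname{Re}\E_{h\in W^a}e_p(\alpha(h))\prod_{\omega\in\{0,1\}^a\setminus\{0\}}v(x+\omega\cdot h),
\]
where $v$ is bounded and $\alpha$ is multiaffine. Put $M'=M/c_a(\eta/3M)$.

We first show that $\varphi$ is within $\eta/3$ in $L^1$ of the convex hull of $M'\Psi$. If not, the separation theorem gives $u$ with $\|u\|_\infty=1$ and
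\[
M\|u\|_{U^{a+1}(W)}\ge\langle u,\varphi\rangle>\eta/3+M'\sup_{\psi\in\Psi}\langle u,\psi\rangle.
\]
Then $\|u\|_{U^{a+1}(W)}\ge\eta/3M$. By Corollary \ref{cor:inv} the right side exceeds $M$, which is impossible.

Since $K\ge(3M'/\eta)^2$, random sampling gives $\psi_1,\dots,\psi_K\in\Psi$ such that $\varphi_1=\frac{M'}K\sum_i\psi_i$ is within $2\eta/3$ of $\varphi$ in $L^1$. Choose an $(a-1)$-rich subspace $W'\le W$ on which the $a$-linear parts of the $K$ associated maps $\alpha$ vanish.

Let $u$ be a function on a coset $X'$ of $W'$, and consider $\E_{x\in X'}u(x)\psi_i(x)$. Write $h=h^0+g$ with $h^0$ fixed and $g\in(W')^a$, and substitute $x=z-g_1-\dots-g_a$. Each factor $v(x+\omega\cdot h)$ is then independent of some $g_l$. By the choice of $W'$, the phase $\alpha(h^0+g)$ is a sum of terms, each independent of some $g_l$. Applying the Cauchy--Schwarz inequality in $g_1,\dots,g_a$ gives
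\[
\Big|\E_{x\in X'}u(x)\psi_i(x)\Big|\le\|u\|_{U^a(W')}.
\]
Now apply the induction hypothesis to $\varphi_1$ on each coset of $W'$, with parameters $M'$ and $\eta/3$.
\end{proof}

For the rest of the paper we fix $0<\delta\le1/2$ and put
\[
\kappa=\frac1{4(m+1)},\qquad\gamma=\frac{\delta^{m+1}}{4(m+2)},\qquad T=\min\{n:(1+\kappa)^n\delta>1\}\asymp\log(1/\delta).
\]
The following definition also depends on an integer $s\ge1$ and a number $0<\eps\le\kappa\delta$. Given these, let $K$ be the least integer allowed by Lemma \ref{lem:flat} for $a=s$, $M=1/\eps$ and $\eta=1/2$. In our applications $s=O(1)$ and $\eps=\delta^{O(1)}$, so that $K\le\exp(O(T^{O(1)}))$.

\begin{definition}\label{def:deep}
A subspace $W\le V$ \emph{controls} $V$ if there is a subspace $Y$, with $P_i(Y)\subseteq V$ for all $i$, such that:
\begin{enumerate}[(i)]
\item $|\Lambda_{X,Y}(f_0,\dots,f_m)|\le\gamma$ whenever the $f_i$ are bounded functions on a coset $X$ of $V$ and $\|f_j\|_{U^{s+1}(W)}\le\eps$ for some $j$;
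\item the values $P_0(y),\dots,P_m(y)$ are distinct for all but at most $\gamma|Y|$ elements $y\in Y$.
\end{enumerate}
Every subspace is \emph{$0$-deep}. A subspace is \emph{$n$-deep} if it is controlled by a subspace that is $s$-rich for the class of $(n-1)$-deep subspaces.
\end{definition}

The next proof gains a constant factor in density at each step, in the spirit of \cite{gt}. It uses the duality argument from the dense model theorem \cite{gowers-hb,rttv}.

\begin{proposition}\label{prop:inc}
If $A$ has density at least $\delta$ on a coset of a $T$-deep subspace, then $A$ contains a nontrivial progression lying in that coset.
\end{proposition}

\begin{proof}
Suppose that $A$ has density $\sigma\ge\delta$ on a coset $X$ of an $n$-deep subspace $V$, where $n\ge1$, and that $A\cap X$ has no nontrivial progression. We show that $A$ has density greater than $\beta=(1+\kappa)\sigma$ on a coset, inside $X$, of an $(n-1)$-deep subspace. This suffices, since $T$ such steps would produce a density greater than $1$.

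Assume there is no such coset. Let $W$ and $Y$ be as in Definition \ref{def:deep}, and let $f=1_A$. We claim that on each coset of $W$ in $X$ there is a function $g$ with $0\le g\le\min(1,\beta)$ and $\|f-g\|_{U^{s+1}(W)}\le\eps$.

If not, the separation theorem gives $\varphi$ with $|\langle u,\varphi\rangle|\le\eps^{-1}\|u\|_{U^{s+1}(W)}$ for all $u$, and with $\langle f-g,\varphi\rangle>1$ whenever $0\le g\le\min(1,\beta)$. Take the partition and the approximating function $\varphi'$ from Lemma \ref{lem:flat}. Let $g$ be the conditional expectation of $f$ on this partition. Then $g\le\beta$ by assumption, and
\[
\langle f-g,\varphi\rangle=\langle f-g,\varphi-\varphi'\rangle\le1/2.
\]
This contradiction proves the claim.

Combining the cosets, we obtain $g$ on $X$ with the same two properties. The function $g/\beta$ takes values in $[0,1]$ and has mean at least $(\sigma-\eps)/\beta\ge1-2\kappa$. Each point $x+P_i(y)$ is uniformly distributed on $X$, so
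\[
\Lambda_{X,Y}(g,\dots,g)\ge\beta^{m+1}\big(1-2\kappa(m+1)\big)\ge\delta^{m+1}/2.
\]
Replacing $g$ by $f$ one entry at a time and using (i), we get $\Lambda_{X,Y}(f,\dots,f)\ge\delta^{m+1}/2-(m+1)\gamma>\gamma$. By (ii), $A\cap X$ contains a nontrivial progression, a contradiction.
\end{proof}

\section{Nested subspaces of a finite field}\label{sec:nest}

We now construct deep subspaces of $\F=\F_q$. Take $r$ and $s$ from Lemma \ref{lem:pet}, and put $\eps=\min(\kappa\delta,\gamma^{2^r}/2)$. Let $\cL$ be the list of all the $L_{j,a}$. For $L\in\cL$ and $h\in\F^r$, write $L_h$ for the additive polynomial $L(h,\cdot)$.

Suppose we are given linear maps $S^i_{L,h}:\F\to\F$ for $1\le i\le T$, $L\in\cL$ and $h\in\F^r$. They will be chosen later as partial right inverses of the $L_h$. To a sequence of subspaces $(U_j,\dots,U_l)$ with consecutive indices in $\{1,\dots,T\}$ we attach two subspaces by recursion. The empty sequence has $V=0$, and
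\begin{align*}
Y(U_j,\dots,U_l)&=U_j+\sum_{L\in\cL}\ \sum_{h\in U_j^r}S^j_{L,h}\,V(U_{j+1},\dots,U_l),\\
V(U_j,\dots,U_l)&=V(U_{j+1},\dots,U_l)+\spn\{P_i(y):1\le i\le m,\ y\in Y(U_j,\dots,U_l)\}.
\end{align*}
These subspaces are monotone in each $U_i$, and appending zero subspaces to the sequence does not change them. The cost of the construction is measured by
\[
\rho_i(U_i)=\dim\spn\{S^i_{L,h}:L\in\cL,\ h\in U_i^r\}.
\]
Below, \emph{polynomial maps} $\F^d\to\F$ and their degrees are understood in coordinates over $\F_p$. We write $\langle z\rangle$ for the span of the entries of $z\in\F^d$.

\begin{lemma}\label{lem:param}
There is $C_0=C_0(m,w)$ with the following property. Let $j\le l$, and let $d\ge2$ satisfy $d\ge\dim U_i$ and $d\ge\rho_i(U_i)$ for $j\le i<l$. Then there are at most $N(d):=d^{C_0^T}$ polynomial maps $\F^d\to\F$, of degree at most $w^T$, whose values at each $z\in\F^d$ span $V(U_j,\dots,U_{l-1},\langle z\rangle)$.
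\end{lemma}

\begin{proof}
Each $P_i$ is a polynomial map of degree at most $w$, since each of its monomials is a product of at most $w$ Frobenius powers of $y$. Let $y_1,\dots,y_n$ be polynomial maps of degree at most $\nu$. Write $P_i(\sum_ac_ay_a(z))$ as a reduced polynomial in $c\in\F_p^n$. Its values span the same space as its coefficients. There are at most $(n+1)^w$ coefficients, and each is a polynomial map of $z$ of degree at most $w\nu$.

Now work outward from $Y(\langle z\rangle)=\langle z\rangle$. If $V(U_{i+1},\dots,\langle z\rangle)$ is spanned by $N$ maps, then $Y(U_i,\dots,\langle z\rangle)$ is spanned by at most $d+dN$ maps with the same degree bound. Hence $V(U_i,\dots,\langle z\rangle)$ is spanned by at most $N+m(d+dN+1)^w$ maps, and the degree bound is multiplied by $w$. There are at most $T$ steps.
\end{proof}

Fix an integer $\Gamma=\exp(O(T))$ so large that, for all $d\ge2$,
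\begin{equation}\label{eq:gamma}
d\big(sw^Td\,N(d)^s+1\big)\le d^\Gamma\qquad\text{and}\qquad\big(|\cL|+(m+1)^2+1\big)p^{rd}\le p^{d^\Gamma}.
\end{equation}

\begin{lemma}\label{lem:shrink}
Let $d_j\le\dots\le d_l$ be integers with $d_j\ge\max(2,K)$. Suppose that $\dim U_i\ge d_i^\Gamma$ for all $i$, and that $d_i\ge\rho_{i'}(U_{i'})$ whenever $j\le i'<i\le l$. Given $K$ multilinear forms on $V(U_j,\dots,U_l)$, each in between $1$ and $s$ variables, there are subspaces $U_i'\le U_i$ of dimension $d_i$ such that all the forms vanish on $V(U_j',\dots,U_l')$.
\end{lemma}

\begin{proof}
We choose the subspaces in order. Suppose the forms vanish on $V(U_j',\dots,U_{i-1}')$, which is trivially true for $i=j$. Put $d=d_i$ and $n=sw^TdN(d)^s+1$. By \eqref{eq:gamma}, $U_i$ contains linearly independent vectors $v_{a,b}$ with $1\le a\le d$ and $1\le b\le n$. For $c\in\F_p^n$, let $z(c)=(\sum_bc_bv_{a,b})_{a\le d}$.

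By Lemma \ref{lem:param}, the vanishing of the forms on $V(U_j',\dots,U_{i-1}',\langle z(c)\rangle)$ is a system of at most $KN(d)^s$ polynomial equations in $c$. Each has degree at most $sw^T$, so the degrees sum to less than $n$. The vector $c=0$ is a solution. By the Chevalley--Warning theorem there is a solution $c\ne0$. The entries of $z(c)$ are then independent, and we take $U_i'=\langle z(c)\rangle$.
\end{proof}

The order of these choices matters. The maps $S^i_{L,h}$ do not depend polynomially on $h$, but they enter only after $U_i'$ has been fixed.

Call $h\in\F^r$ \emph{generic} if $L_h\ne0$ for all $L\in\cL$ and
\[
\partial_{h_1}\cdots\partial_{h_v}(P_a-P_b)\ne0\qquad\text{for all }a\ne b,\text{ where }v=\wt(P_a-P_b).
\]
By \eqref{eq:wt}, this iterated difference is a nonzero polynomial in $h$ that does not involve $y$. Let $I_i(U_i)$ be the subspace of all $x\in\F$ with $L_h(S^i_{L,h}x)=x$ for every $L\in\cL$ and every linearly independent $h\in U_i^r$. Let $\theta_i(U_i)$ be its codimension.

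\begin{definition}
A sequence $(U_j,\dots,U_l)$ is \emph{admissible} if, for every $i$, all linearly independent tuples in $U_i^r$ are generic and $V(U_{i+1},\dots,U_l)\subseteq I_i(U_i)$.
\end{definition}

Admissibility is preserved when the first term is deleted and when the terms are replaced by subspaces.

\begin{proposition}\label{prop:deep}
There are integers $b\le\exp(O(T^{O(1)}))$ and $\Omega\le\exp(O(T^2))$, with $b\ge2$ and $\Omega\ge\Gamma$, such that the following holds. If $(U_1,\dots,U_T)$ is admissible and
\[
\dim U_i\ge b_i^\Omega,\qquad\text{where }b_i=\max\big(b,\rho_1(U_1),\dots,\rho_{i-1}(U_{i-1})\big),
\]
then $V(U_1,\dots,U_T)$ is $T$-deep.
\end{proposition}

\begin{proof}
Let $b$ be the least integer with $b\ge\max(2,K)$ and $p^{r-b}\le\eps$, and put $\Omega=\Gamma^{sT}$. We prove the following by induction on $n$: if $j=T-n+1$ and $U_i'\le U_i$ has dimension at least $b_i^{\Gamma^{sn}}$ for $j\le i\le T$, then $V=V(U_j',\dots,U_T')$ is $n$-deep. The case $n=0$ is trivial.

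Let $n\ge1$, and put $Y=Y(U_j',\dots,U_T')$ and $W=V(U_{j+1}',\dots,U_T')$. By the induction hypothesis and $s$ applications of Lemma \ref{lem:shrink}, $W$ is $s$-rich for the $(n-1)$-deep subspaces. It remains to show that $W$ controls $V$.

A random $h\in(U_j')^r$ is linearly dependent with probability at most $p^{r-b}\le\eps$. For independent $h$, admissibility gives
\[
L_h(Y)\supseteq L_h(S^j_{L,h}W)=W\qquad\text{for all }L\in\cL.
\]
So Lemma \ref{lem:pet}(ii) with $H=U_j'$ gives $|\Lambda_{X,Y}(f_0,\dots,f_m)|^{2^r}\le\|f_i\|_{U^{s+1}(W)}+\eps$ for every $i$. This proves condition (i) of Definition \ref{def:deep}.

For condition (ii), suppose that a difference $P$ of two members of $\cP$ vanishes on a proportion $\xi$ of $Y$, and let $v=\wt P$. By the Cauchy--Schwarz inequality, $P$ vanishes at all the points $y+\omega\cdot h$, $\omega\in\{0,1\}^v$, for a proportion at least $\xi^{2^v}$ of the pairs $(y,h)\in Y\times(U_j')^v$. No such $h$ extends to a generic tuple, so $\xi^{2^v}\le p^{r-b}$. After increasing $b$ by $O(1)$ at the outset, this gives $\xi\le\gamma/(m+1)^2$. Summing over the pairs of members proves (ii).
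\end{proof}

Admissible sequences can be built one term at a time. We use Warning's second theorem \cite{warning}: if a system of polynomial equations on $\F_p^n$ has a solution, and the degrees sum to $\nu$, then its solutions have density at least $p^{-\nu}$.

\begin{lemma}\label{lem:extend}
Let $(U_1,\dots,U_{l-1})$ be admissible, where $l\le T$. Let $d\ge2$ satisfy $d\ge\dim U_i$ and $d\ge\rho_i(U_i)$ for $i<l$, and put $\theta=\sum_{i<l}\theta_i(U_i)$. If $\F'\subseteq\F$ is a subfield with
\[
|\F'|>Dp^{d^\Gamma(1+\theta)},
\]
then there is a subspace $U_l\le\F'$ of dimension $d$ such that $(U_1,\dots,U_l)$ is admissible.
\end{lemma}

\begin{proof}
Choose $z\in(\F')^d$ uniformly at random. By Lemma \ref{lem:param}, the conditions
\[
V(U_{i+1},\dots,U_{l-1},\langle z\rangle)\subseteq I_i(U_i)\qquad(i<l)
\]
form a system of at most $\theta N(d)$ equations over $\F_p$, each of degree at most $w^T$. They hold at $z=0$. So they hold with probability at least $p^{-\theta d^\Gamma}$.

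Any $r$ linear combinations of the entries of $z$ with independent coefficient vectors form a uniformly random element of $(\F')^r$. By the Schwartz--Zippel lemma, this element fails to be generic with probability at most $(|\cL|+(m+1)^2)D/|\F'|$. There are at most $p^{rd}$ choices of coefficients. Also, the entries of $z$ are dependent with probability at most $p^d/|\F'|$. By \eqref{eq:gamma}, these failures have total probability at most $Dp^{d^\Gamma}/|\F'|<p^{-\theta d^\Gamma}$. Hence $U_l=\langle z\rangle$ works for some $z$.
\end{proof}

\section{Arbitrary polynomials over arbitrary fields}\label{sec:all}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $S^i_{L,h}$ be any linear map that is a right inverse of $L_h$ on the image $L_h(\F)$. A nonzero polynomial $L_h$ has at most $D$ roots, so its image has codimension at most $\log_pD$. Hence a term $U_i$ of dimension $d_i$ in an admissible sequence satisfies
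\[
\rho_i(U_i)\le|\cL|p^{rd_i}\qquad\text{and}\qquad\theta_i(U_i)\le|\cL|p^{rd_i}\log_pD.
\]

Put $d_1=b^\Omega$ and $d_{i+1}=(|\cL|p^{rd_i})^\Omega$. Since $d_i\ge\Omega\ge\Gamma$, we have $d_{i+1}\le\exp(O(d_i^2))$. So $d_T$ is at most a tower of exponentials of height $O(T)$. By Lemma \ref{lem:extend} with $\F'=\F$, there is an admissible sequence with dimensions $d_1,\dots,d_T$, provided that
\[
\frac{\log q}{\log D}\ge\exp(C_1d_T^2)
\]
for a suitable constant $C_1$. This holds if $\log^*(\log q/\log D)\ge C_2\log(1/\delta)$. In that case Propositions \ref{prop:deep} and \ref{prop:inc} give $\ex(\cP,\F_q)<\delta$. Solving for $\delta$ proves the theorem.
\end{proof}

\section{Fields with many subfields}\label{sec:most}

The tower in Section \ref{sec:all} arises because $\rho_i(U_i)$ is exponential in $\dim U_i$. When $U_i$ lies in a subfield, the right inverses can be chosen from a much smaller space. In this section $\cP$ has coefficients in $\F_p$, so the same is true of every $L\in\cL$.

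\begin{lemma}\label{lem:subfield}
Let $e\mid k$. There is a subspace $I\le\F_q$ of codimension $O_{p,D}(e)$, and a space $\mathcal S$ of linear maps $\F_q\to\F_q$ of dimension $O_{p,D}(e^2)$, with the following property. For every nonzero additive polynomial $L\in\F_{p^e}[y]$ of degree at most $D$, some $S\in\mathcal S$ satisfies $L(Sx)=x$ for all $x\in I$.
\end{lemma}

\begin{proof}
Under composition, the additive polynomials over $\F_{p^e}$ form a ring $\F_{p^e}\{\tau\}$, where $\tau(y)=y^p$. This ring has no zero divisors, it has division with remainder, and $\tau^e$ is central in it. Put
\[
n=\lceil\log_pD\rceil,\qquad\lambda=|\mathrm{GL}_n(\F_p)|,\qquad M=\tau^{ne}(\tau^{\lambda e}-1).
\]
Then $M$ is central.

Since $\F_{p^e}$ is perfect, we can write $L=\tau^\nu L'$, where $\nu\le n$ and $L'$ has distinct roots. These roots form a subspace of $\overline{\F}_p$ of dimension at most $n$. The map $\tau^e$ acts invertibly on this subspace, so $\tau^{\lambda e}$ fixes every root. Division with remainder therefore gives $\tau^{\lambda e}-1=Z'L'$. Hence $M=ZL$, where $Z=Z'\tau^{ne-\nu}$. Now $LZL=LM=ML$, and so $LZ=M$.

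Let $I=M(\F_q)$, which has codimension at most $\lambda e$. Let $M^-$ be a linear map that is a right inverse of $M$ on $I$. Then $S=ZM^-$ is a right inverse of $L$ on $I$. The element $Z$ has degree at most $(n+\lambda)e$ in $\tau$, and such elements form a space of dimension $O(e^2)$.
\end{proof}

\begin{proposition}\label{prop:div}
There is $C=C(p,\cP)$ with the following property. Put $e_0=2$, and suppose $k$ has divisors $e_1,\dots,e_T$ with $e_i\ge e_{i-1}^{\exp(CT^2)}$ for $1\le i\le T$. Then $\ex(\cP,\F_{p^k})<\delta$.
\end{proposition}

\begin{proof}
For $h\in\F_{p^{e_i}}^r$ with $L_h\ne0$, take $S^i_{L,h}$ from Lemma \ref{lem:subfield} with $e=e_i$. In all other cases put $S^i_{L,h}=0$. A term $U_i\le\F_{p^{e_i}}$ of an admissible sequence then satisfies $\rho_i(U_i)\le C_1e_i^2$ and $\theta_i(U_i)\le C_1e_i$, for an integer $C_1=C_1(p,\cP)$.

Put $d_i=(C_1be_{i-1}^2)^\Omega$. If $C$ is large enough, then
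\[
e_i>\log_pD+d_i^\Gamma(1+C_1Te_{i-1}).
\]
So Lemma \ref{lem:extend} gives an admissible sequence with $U_i\le\F_{p^{e_i}}$ and $\dim U_i=d_i$. Now apply Propositions \ref{prop:deep} and \ref{prop:inc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:most}]
Write $\Theta(k)=(\log\log k)^{2/3}$. Let $\cK$ consist of those $k\ge3$ that have divisors $e_1,\dots,e_n$ with
\[
n\ge\tfrac14\Theta(k)^{1/2}\qquad\text{and}\qquad e_i\ge e_{i-1}^{\exp\Theta(k)}\quad(1\le i\le n),
\]
where $e_0=2$. For $k\in\cK$, Proposition \ref{prop:div} applies whenever $T\le c_1\Theta(k)^{1/2}$, for a small constant $c_1=c_1(p,\cP)$. Since $T\asymp\log(1/\delta)$, this gives the stated bound.

To see that $\cK$ has density $1$, let $x$ be large, and put $\Theta=\Theta(x)$ and $n=\lceil\Theta^{1/2}/4\rceil$. For $1\le i\le n$, consider the primes $\ell$ with
\[
2i\Theta\le\log\log\ell\le(2i+1)\Theta.
\]
They are smaller than $\exp((\log x)^{3/4})$, and by Mertens's theorem their reciprocals sum to $\Theta+O(1)$. By the Tur\'an--Kubilius inequality, only $O(x/\Theta)$ integers up to $x$ are divisible by none of them. So all but $O(nx/\Theta)=o(x)$ integers $k\le x$ have a prime factor in each of the $n$ ranges, and these integers lie in $\cK$.

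Finally, if $k$ is a large power of a fixed integer $a\ge2$, take $e_i=a^{\lceil\exp(2i\Theta(k))\rceil}$ for $1\le i\le\lceil\Theta(k)^{1/2}/4\rceil$.
\end{proof}

\section{Separable polynomials}\label{sec:sep}

For a separable family, a bounded sum of the subspaces $L_h(Y)$ contains a large part of an ideal. We can then clear denominators instead of inverting $L_h$. To pass to such sums we use Kuca's concatenation theorem.

\begin{theorem}[{\cite[Proposition 2.3]{kuca}}]\label{thm:concat}
For all $s,\ell\ge1$ there are $s',n,C$ with the following property. Let $G_{a,i}\le V$ be subspaces, where $1\le a\le s$ and $i$ ranges over a finite set $J$. Then every bounded function $f$ on a coset of $V$ satisfies
\[
\Big(\E_{i\in J}\|f\|_{G_{1,i},\dots,G_{s,i}}\Big)^C\le\E_{i_1,\dots,i_n\in J}\|f\|_{G_1',\dots,G_{s'}'}.
\]
Here each $G_b'$ has the form $G_{a,i_{\nu_1}}+\dots+G_{a,i_{\nu_\ell}}$, where $a$ and the distinct indices $\nu_1,\dots,\nu_\ell$ depend only on $b$, $s$ and $\ell$.
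\end{theorem}

The cited proposition is the case $\ell=2$. Applying it again with index set $J^n$ doubles $\ell$, and surplus summands can be discarded by monotonicity.

\begin{lemma}\label{lem:cramer}
Let $\cP$ be a separable family in $\F_p[y]$, let $L\in\cL$, and let $\pi$ be the least power of $p$ with $\pi\ge D$. Then there are $\ell\ge1$ and polynomials $\Pi\ne0$ and $Z_1,\dots,Z_\ell$ over $\F_p$, in $r$-tuples of variables $h^{(1)},\dots,h^{(\ell)}$, such that
\[
\sum_{\nu=1}^\ell L\big((h^{(\nu)})^\pi,Z_\nu y\big)=\Pi y.
\]
Here powers of tuples are taken coordinatewise.
\end{lemma}

\begin{proof}
Write $L(h,y)=\sum_ac_a(h)y^{p^a}$. Then $L(h^\pi,y)=\sum_a(b_a(h)y)^{p^a}$, where $b_a=c_a^{\pi/p^a}$. With $\mu$ as in Lemma \ref{lem:pet}(iii), the monomial $\mu^\pi$ occurs in $b_0$ and in no other $b_a$.

Put $\beta_1=b_0$, and let $\beta_2,\dots,\beta_\ell$ be a basis of $\spn\{b_a:a\ge1\}$. The $\beta_i$ are linearly independent, so $\Pi=\det(\beta_i(h^{(\nu)}))_{i,\nu}$ is a nonzero polynomial. Let the $Z_\nu$ be the cofactors of the first row. Then $\sum_\nu b_a(h^{(\nu)})Z_\nu$ equals $\Pi$ for $a=0$ and vanishes for $a\ge1$.
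\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
We work in $\F_p[t]$. For nonconstant $z\in\F_p[t]$, put
\[
R(z,M)=\spn\{z,z^2,\dots,z^M\}.
\]
Apply Theorem \ref{thm:concat} with the value of $s$ from Lemma \ref{lem:pet} and the largest $\ell$ from Lemma \ref{lem:cramer}. From now on, the parameter $s$ of Definition \ref{def:deep} is the resulting $s'$. We take $\eps=\delta^{C_1}$ and $u=\lceil C_2\log(1/\delta)\rceil$, where $C_1$ and then $C_2$ are chosen sufficiently large.

\medskip
\underline{Claim 1}: There is an integer $M_0\le\delta^{-O(1)}$ with the following property. If $M\ge D(M_0+1)(M'+2)$, then $R(z,M)$ is controlled by $R(z',M')$ for some nonconstant $z'$.

Let $Y=R(z,M_1)$, where $M_1=(M_0+1)(M'+2)$, so that $P_i(Y)\subseteq R(z,M)$. Evaluate all the polynomials $\Pi$ and $Z_\nu$ of Lemma \ref{lem:cramer}, for all $L\in\cL$, at all tuples with entries in $R(z,u)$. This gives $\delta^{-O(1)}$ elements of $\F_p[z]$, each of degree $O(u)$ in $z$. Let $\Pi^*$ be the product of the nonzero values of the polynomials $\Pi$. Choose $M_0\le\delta^{-O(1)}$, independent of $z$, to exceed $\pi u$ and the degrees in $z$ of $\Pi^*$ and of all the values of the $Z_\nu$.

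Put $z'=\Pi^*z$ and $W=R(z',M')$. If $\Pi\ne0$ at a tuple $(h^{(\nu)})$, then Lemma \ref{lem:cramer} gives
\[
\sum_\nu L\big((h^{(\nu)})^\pi,Y\big)\supseteq\Pi\cdot R(z,M_1-M_0)\supseteq\Pi^*\cdot R(z,M_1-2M_0)\supseteq W.
\]
By the Schwartz--Zippel lemma, $\Pi$ vanishes at a random tuple with probability $O(p^{-u})$. Apply Lemma \ref{lem:pet}(ii) with $H=\{h^\pi:h\in R(z,u)\}\le Y$, and then Theorem \ref{thm:concat}. For every $j$ we obtain
\[
|\Lambda_{X,Y}(f_0,\dots,f_m)|^{O(1)}\le\|f_j\|_{U^{s+1}(W)}+O(p^{-u}).
\]
This gives condition (i) of Definition \ref{def:deep}. Condition (ii) holds because $|Y|\ge p^u$ and each $P_i-P_j$ has at most $D$ roots.

\medskip
\underline{Claim 2}: Let $M'\ge2sK$ and $M\ge(M')^{s+3}$. Then any $K$ multilinear forms on $R(z,M)$, each in between $1$ and $s$ variables, vanish on a common subspace $R(z',M')\le R(z,M)$ with $z'$ nonconstant.

Put $n=sK(M')^{s+1}+1$ and $z'=\sum_{i=1}^nc_iz^i$, where $c\in\F_p^n$. Since $nM'\le M$, we have $R(z',M')\le R(z,M)$. The vanishing of the forms on $R(z',M')$ is a system of at most $K(M')^s$ equations in $c$, each of degree at most $sM'$. It has the solution $c=0$, so the Chevalley--Warning theorem gives a solution $c\ne0$.

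\medskip
Let $b=\max(2sK,3D(M_0+1))$, so that $b\le\exp(O(T^{O(1)}))$. Each level of depth needs one application of Claim 1 and $s$ applications of Claim 2. By induction on $n$, the subspace $R(z,M)$ is therefore $n$-deep whenever $M\ge b^{C_3^n}$, where $C_3=(s+3)^s+1$. As $T\asymp\log(1/\delta)$, it follows that $R(t,k-1)$ is $T$-deep whenever $k\ge\exp(\delta^{-C_4})$.

A set of density at least $\delta$ in $\{x\in\F_p[t]:\deg x<k\}$ has density at least $\delta$ on some coset of $R(t,k-1)$. Proposition \ref{prop:inc} now gives the statement for $\F_p[t]$. Finally, reduction modulo an irreducible polynomial of degree $k$ is a ring homomorphism that maps $\{x:\deg x<k\}$ bijectively onto $\F_{p^k}$. It carries nontrivial progressions in this set to nontrivial progressions, which gives the statement for $\F_{p^k}$.
\end{proof}

\end{document}
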